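\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cZ}{\mathcal{Z}}

\title[Symmetric Chabauty and Non-Split Cartan Curves]{Symmetric Chabauty and Points of Low Degree on Non-Split Cartan Modular Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Chabauty's method for the $d$-th symmetric power of a curve of genus $g$ and Mordell--Weil rank $r$. We prove that if $r<g-d(d-1)$, then the method isolates every point of degree $d$, apart from those parametrised by finitely many auxiliary curves. These curves come from correspondences of explicitly bounded degree. No other assumption is made on the Jacobian. As an application, for large primes $p$, the points of degree at most $p^{1-\varepsilon}$ on $X_{ns}(p)$ with no isogenous conjugates lie in an effectively computable finite set. When $p\equiv 7 \pmod 8$ the exponent we obtain is $0.84$.
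\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A standard tool for finding the points of degree $d$ on a curve is Chabauty's method for symmetric powers, developed by Siksek \cite{Siksek}. Michaud-Rodgers \cite{MR} used it to show that every quadratic point on the non-split Cartan modular curve $X_{ns}(13)$ lies above a rational point of $X_{ns}^+(13)$. He observed that the computations cannot be continued to larger primes, and asked for a theoretical argument.

There is a basic obstacle to a general theory. Write $g$ for the genus of the curve and $r$ for the rank of its Jacobian. For $d=1$, the condition $r<g$ guarantees that the Chabauty set is finite. For $d\geq 2$ no condition on the rank can do this, because the Chabauty set may have components of positive dimension. On $X_{ns}(13)$ the quotient $X_{ns}^+(13)$ gives one, and it is checked by computation that no other component causes trouble. In this paper we show that, for an arbitrary curve of small enough rank, every point that the method fails to isolate comes from a correspondence of low degree.

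Let $X$ be a smooth projective geometrically connected curve of genus $g\geq2$ over a number field $K$, with Jacobian $J$. A \emph{negative correspondence} is an irreducible curve on $(X\times X)_{\overline K}$, other than the diagonal, with negative self-intersection. Its \emph{degree} is the larger of the degrees of its two projections. For example, the negative correspondences of degree $1$ are the graphs of the non-trivial automorphisms. We call a point $P\in X(\overline K)$ \emph{$\kappa$-exceptional} if no pair of distinct $K$-conjugates of $P$ lies on a negative correspondence of degree at most $\kappa$. The points of degree $d$ that are not $\kappa$-exceptional come from points of smaller degree on finitely many auxiliary curves (Lemma \ref{curves}).

\begin{theorem}[Main theorem]\label{main}
Let $d\geq2$, and suppose that $J(K)$ has rank $r<g-d(d-1)$. Put
\[ \kappa=\frac{(g-1)(d-1)^2}{g-r-d(d-1)}. \]
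Then, for every finite place $v$ of $K$, every $\kappa$-exceptional point of degree $d$ over $K$ is isolated in the $v$-adic Chabauty set.
\end{theorem}

The Chabauty set is defined in Section 2.3. The conclusion fails for every smooth plane curve of degree $d\geq4$, whatever its rank and whatever the value of $\kappa$ (see Section 5). Such a curve has genus $(d-1)(d-2)/2$, so one should not expect to improve the term $d(d-1)$ by much more than a factor of $2$.

When $J$ has a large quotient of rank zero, the result becomes effective.

\begin{theorem}\label{rankzero}
Let $d\geq 2$, and suppose that $J$ has a quotient $A$ over $K$ of dimension $a>(d-1)^2$ with $A(K)$ finite. Put
\[ \kappa=\frac{(g-1)(d-1)^2}{a-(d-1)^2}. \]
Then the $\kappa$-exceptional points of degree $d$ over $K$ lie in a finite set that can be effectively computed from $X$ and the map $J\to A$.
\end{theorem}

For $X_{ns}(13)$ we have $g=8$ and we may take $a=5$ by \cite{MR}. With $d=2$ this gives $\kappa=7/4$. The only non-trivial automorphism of this curve is its modular involution \cite{DLM}, so the $\kappa$-exceptional quadratic points are exactly the points called exceptional in \cite{MR}.

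For larger $p$ we can let the degree grow with $p$. Put $\ell_p=2$ if $p\equiv1\pmod 4$, and let $\ell_p$ be the least quadratic non-residue modulo $p$ if $p\equiv 3\pmod 4$.

\begin{theorem}\label{cartan}
Let $\varepsilon>0$, and let $p$ be a prime that is sufficiently large in terms of $\varepsilon$. There is an effectively computable finite set $\Sigma_p\subset X_{ns}(p)(\overline\Q)$ with the following property. Let $P\notin\Sigma_p$ be a non-cuspidal point of $X_{ns}(p)$ with
\[ [\Q(P):\Q]\leq p^{1-\varepsilon}/\ell_p, \]
and let $E$ be the corresponding elliptic curve. Then there is a subfield $F\subsetneq\Q(P)$ such that $E$ is isogenous over $\overline\Q$ to all of its $F$-conjugates.
\end{theorem}

We have $\ell_p=2$ unless $p\equiv7\pmod 8$. Burgess's bound $\ell_p\ll_\varepsilon p^{1/(4\sqrt e)+\varepsilon}$ \cite{Burgess} shows that the theorem covers all degrees up to $p^{0.84}$ for every large prime. The zero-free half-plane for Dirichlet $L$-functions announced in \cite{QRH} would give the range $p^{1-\varepsilon}$ for every large prime. That there are finitely many points of these degrees follows from \cite{Abramovich, Frey}, but that argument rests on Faltings's theorem and is not effective.

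\begin{corollary}
Let $p$ be as in Theorem \ref{cartan}. Let $K$ be a number field of degree at most $p^{1-\varepsilon}/\ell_p$ whose only subfields are $\Q$ and $K$. Let $E/K$ be an elliptic curve whose mod $p$ Galois image lies in a non-split Cartan subgroup. If $j(E)\notin j(\Sigma_p)$, then $E$ is a $\Q$-curve, and so it is a quotient of some $J_1(N)$ over $\overline\Q$.
\end{corollary}

\begin{proof}
The curve $E$ gives a non-cuspidal point $P\in X_{ns}(p)(K)$ outside $\Sigma_p$. The field $F$ of Theorem \ref{cartan} can only be $\Q$. The last statement follows from \cite{RibetQ, KW}.
\end{proof}

We now compare these results with earlier work. The general bounds for symmetric powers in \cite{Park, GM} are conditional on hypotheses about the Chabauty set. The bound of Caro and Pasten \cite{CP} is unconditional, and concerns surfaces and rank at most $1$. If $J$ is geometrically simple and $r+d\leq g$, then the Chabauty set is finite by the work of Ax \cite{Ax1, Ax2}; for the use of such results in Chabauty's method see Dogra \cite{Dogra}. Modular Jacobians are far from simple, and Theorem \ref{main} allows any decomposition. The first step of our proof is Ax's argument. The second is related to the Castelnuovo--Severi inequality, to the genus bounds of \cite{AH, KV} for curves with infinitely many points of degree $d$, and to the rank bounds for design matrices in \cite{DSW}.

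Our results fall short of the conjecture in \cite{MR} that every quadratic point on $X_{ns}(p)$ lies above a rational point of $X_{ns}^+(p)$. We do not show that $\Sigma_p$ can be taken to be empty, and we do not determine the points with isogenous conjugates. The latter include the points above $X_{ns}^+(p)(\Q)$, which are the subject of Serre's uniformity question.

The paper is organised as follows. Section 2 collects the facts we need on correspondences and Chabauty sets. In Section 3 we prove Theorems \ref{main} and \ref{rankzero}. In Section 4 we describe the correspondences of low degree on $X_{ns}(p)$ and deduce Theorem \ref{cartan}. Section 5 discusses the limits of the method.

\section{Correspondences and Chabauty Sets}

\subsection{Correspondences}

In this subsection we work over $\C$. On the regular differentials of a compact Riemann surface we use the inner product $\langle\omega,\eta\rangle=i\int\omega\wedge\overline\eta$. Pullback by a map of degree $k$ multiplies it by $k$.

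Let $Z\subset X\times X$ be an irreducible curve that is not a fibre of either projection. Let $Z'$ be its normalisation, and let $p_1,p_2\colon Z'\to X$ be the projections, of degrees $u_1$ and $u_2$. Define an endomorphism $M_Z$ of $H^0(X,\Omega^1)$ by
\[ \langle M_Z\omega,\eta\rangle=\langle p_2^*\omega,p_1^*\eta\rangle, \]
and write $\|M_Z\|$ for its Hilbert--Schmidt norm. The K\"unneth decomposition of the class of $Z$ gives the classical formula \cite[\S11.5]{BL}
\begin{equation}\label{kunneth}
Z^2=2u_1u_2-2\|M_Z\|^2.
\end{equation}

\begin{lemma}\label{adjunction}
We have $\|M_Z\|^2\leq u_2(u_1+g-1)$.
\end{lemma}

\begin{proof}
By the adjunction formula and the Riemann--Hurwitz formula for $p_1$,
\[ Z^2+(2g-2)(u_1+u_2)=2p_a(Z)-2\geq 2g(Z')-2\geq(2g-2)u_1. \]
So $Z^2\geq-(2g-2)u_2$, and we apply \eqref{kunneth}.
\end{proof}

It follows that the correspondences of degree at most $\kappa$ lie in finitely many cohomology classes. Distinct irreducible curves meet non-negatively, so each class contains at most one negative correspondence. There are therefore finitely many negative correspondences of degree at most $\kappa$. They are permuted by $\mathrm{Aut}(\C/K)$, so each is defined over $\overline K$. Their union, which we denote $\cZ_\kappa$, is defined over $K$ and is stable under exchanging the two factors.

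\subsection{Non-Exceptional Points}

For $m\geq2$ and $(x_1,\dots,x_m)\in X^m$, consider the graph on $\{1,\dots,m\}$ in which $i$ and $j$ are joined when $(x_i,x_j)\in\cZ_\kappa$. Let $C_m$ be the image in the symmetric power $X^{(m)}$ of the locus where this graph is connected. It is closed and defined over $K$. Both projections of $\cZ_\kappa$ are finite, so on this locus $x_1$ determines the other coordinates up to finitely many choices. Hence $\dim C_m\leq1$.

\begin{lemma}\label{curves}
Suppose that $P\in X(\overline K)$ is not $\kappa$-exceptional. Then there is a field $K\subseteq F\subsetneq K(P)$ such that any two $F$-conjugates of $P$ are joined by a chain of $F$-conjugates in which consecutive pairs lie on $\cZ_\kappa$. In particular their sum is a point of $C_m(F)$, where $m=[K(P):F]$.
\end{lemma}

\begin{proof}
Form the graph above on the $K$-conjugates of $P$. It has an edge, and $\mathrm{Gal}(\overline K/K)$ acts on it, transitively on the vertices. So the connected component of $P$ has at least two vertices. The stabiliser of this component contains $\mathrm{Gal}(\overline K/K(P))$ and acts transitively on it. Take $F$ to be the fixed field of this stabiliser.
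\end{proof}

\subsection{The Chabauty Set}

It is convenient to order the points and work on $X^d$. To avoid choosing a base point we use the map
\[ \iota\colon X^d\longrightarrow J,\qquad (x_1,\dots,x_d)\longmapsto\big[(2g-2)(x_1+\dots+x_d)-dK_X\big], \]
where $K_X$ is the canonical class. We identify the regular differentials on $J$ and on $X$. For such a differential $\omega$ we put
\[ \omega^{(d)}=x_1^*\omega+\dots+x_d^*\omega. \]
This is a closed form on $X^d$, and $\iota^*\omega=(2g-2)\,\omega^{(d)}$.

Fix a finite place $v$ and an embedding $\overline K\subset\overline{K}_v$. For each $\omega$, integration gives a locally analytic homomorphism $\lambda_\omega\colon J(\overline K_v)\to\overline K_v$ with differential $\omega$. Let $V\subseteq H^0(X_{K_v},\Omega^1)$ be the space of those $\omega$ for which $\lambda_\omega$ vanishes on $J(K)$. Then $\dim V\geq g-r$. The \emph{Chabauty set} is the common zero locus in $X^d(\overline K_v)$ of the functions $\lambda_\omega\circ\iota$, for $\omega\in V$.

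A point $\mathbf{x}$ of this set is \emph{isolated} if the quotient of the completed local ring of $X^d_{\overline K_v}$ at $\mathbf{x}$ by these functions has dimension zero. A point $P$ of degree $d$, with conjugates $P_1,\dots,P_d$, gives a point $(P_1,\dots,P_d)$ of the Chabauty set. We say that $P$ is isolated if this point is.

Only finitely many points of degree $d$ can be isolated. Indeed, they all give points of $X^d(L)$ for one finite extension $L$ of $K_v$. This compact set is covered by finitely many closed polydiscs on which the functions $\lambda_\omega\circ\iota$ are analytic. An affinoid algebra is noetherian, so each polydisc contains finitely many isolated zeros.

\section{Points of Degree $d$ on an Arbitrary Curve}

The proof of Theorem \ref{main} has two steps.
\begin{itemize}
\item Algebraisation step: through a non-isolated point there passes an algebraic curve on which many of the forms $\omega^{(d)}$ vanish.
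\item Intersection step: some projection of this curve to $X\times X$ is a negative correspondence of low degree.
\end{itemize}

\subsection{Algebraisation Step}

The following argument is due to Ax \cite{Ax1, Ax2}. We include it to keep track of the dimensions.

\begin{proposition}\label{algebraise}
Let $\mathbf{x}$ be a non-isolated point of the Chabauty set. Then, over $\overline K_v$, there is a smooth connected projective curve $B$, a non-constant map $B\to X^d$ whose image contains $\mathbf{x}$, and a space $U$ of regular differentials on $X$ with
\[ \dim U\geq g-r-d+1, \]
such that $\omega^{(d)}$ pulls back to zero on $B$ for all $\omega\in U$.
\end{proposition}

\begin{proof}
Write $k=\overline K_v$. The complete local ring defining the Chabauty set at $\mathbf{x}$ has a quotient which is a domain of dimension one, and the normalisation of this domain is $k[[t]]$. We obtain a non-constant formal arc $\mathrm{Spec}\,k[[t]]\to X^d$, centred at $\mathbf{x}$, on which the functions $\lambda_\omega\circ\iota$ vanish for $\omega\in V$. Let $W$ be its Zariski closure. This is an irreducible variety of positive dimension containing $\mathbf{x}$, and $k(W)$ is a subfield of $R=k((t))$.

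As the characteristic is zero, $R\otimes_{k(W)}\Omega_{k(W)/k}$ is a subspace of the space $\Omega_{R/k}$ of K\"ahler differentials, of dimension $\dim W\leq d$ over $R$. Contraction with $\partial=d/dt$ is a non-zero linear form on this subspace. Its kernel $H$ therefore has dimension at most $d-1$.

For $\omega\in V\otimes k$, let $\omega'$ be the image of $\omega^{(d)}$ in $\Omega_{k(W)/k}$. Differentiating $\lambda_\omega\circ\iota$ along the arc shows that $\omega'\in H$. Since $\omega'$ is also closed, Cartan's formula shows that it is killed by the Lie derivative $\mathcal{L}_\partial$.

We claim that forms $\omega'_1,\dots,\omega_n'$ that are linearly dependent over $R$ are linearly dependent over $k$. Take a relation $\sum f_i\omega_i'=0$ with as few terms as possible, scaled so that one coefficient is $1$. Applying $\mathcal{L}_\partial$ gives the shorter relation $\sum(\partial f_i)\omega_i'=0$. So each $\partial f_i$ is zero and each $f_i$ lies in $k$, as claimed.

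It follows that the map $\omega\mapsto\omega'$ has rank at most $d-1$ over $k$. Let $U$ be its kernel. For $\omega\in U$ the form $\omega^{(d)}$ vanishes on the smooth locus of $W$. We take $B$ to be the normalisation of an irreducible curve in $W$ that passes through $\mathbf{x}$ and meets this locus.
\end{proof}

\subsection{Intersection Step}

We have no control on the genus or the degree of $B$. The point of the next result is that none is needed.

\begin{proposition}\label{intersect}
Let $d\geq2$. Let $B$ be a smooth connected projective curve over $\C$, and let $x_1,\dots,x_d\colon B\to X$ be maps, not all constant. Suppose that
\[ x_1^*\omega+\dots+x_d^*\omega=0 \]
for all $\omega$ in a space $U$ of regular differentials of dimension $a>(d-1)^2$. Then, for some $i\neq j$, the image of $(x_i,x_j)$ is a negative correspondence of degree at most
\[ \frac{(g-1)(d-1)^2}{a-(d-1)^2}. \]
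\end{proposition}

\begin{proof}
Choose $i$ so that $n=\deg x_i$ is maximal, where constant maps have degree $0$. Then $n>0$. Let $\omega_1,\dots,\omega_a$ be an orthonormal basis of $U$, and put
\[ t_j=\mathrm{Re}\sum_{m=1}^a\langle x_j^*\omega_m,x_i^*\omega_m\rangle,\qquad j=1,\dots,d. \]
We have $t_i=an$, and by hypothesis $t_1+\dots+t_d=0$. So there is some $j\neq i$ with
\begin{equation}\label{negative}
t_j\leq-\frac{an}{d-1}.
\end{equation}
In particular $x_j$ is not constant and $x_j\neq x_i$.

Let $Z$ be the image of $(x_i,x_j)$. It is neither a fibre nor the diagonal. Write $e$ for the degree of $B\to Z$. In the notation of Section 2.1 we have $u_1=n/e$, and $u_2\leq u_1$ by the choice of $i$. Moreover
\[ t_j=e\,\mathrm{Re}\sum_{m=1}^a\langle M_Z\omega_m,\omega_m\rangle. \]
The Cauchy--Schwarz inequality gives $|t_j|\leq e\sqrt a\,\|M_Z\|$. Combining this with \eqref{negative}, we obtain
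\begin{equation}\label{lower}
\|M_Z\|^2\geq\frac{a\,u_1^2}{(d-1)^2}.
\end{equation}
The right-hand side is larger than $u_1^2\geq u_1u_2$, so $Z^2<0$ by \eqref{kunneth}. Finally, Lemma \ref{adjunction} and \eqref{lower} give
\[ \frac{a\,u_1^2}{(d-1)^2}\leq u_1(u_1+g-1), \]
which rearranges to the stated bound for $u_1$.
\end{proof}

\subsection{Completing the Proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P$ be a non-isolated point of degree $d$, with conjugates $P_1,\dots,P_d$. Apply Proposition \ref{algebraise} to $(P_1,\dots,P_d)$, and shrink $U$ so that its dimension is $a=g-r-d+1$. Then
\[ a-(d-1)^2=g-r-d(d-1)>0. \]
Choose an isomorphism of fields $\overline K_v\cong\C$. By Proposition \ref{intersect}, the image of $B$ under some pair of coordinates $(x_i,x_j)$ is a component of $\cZ_\kappa$. It contains $(P_i,P_j)$, so $P$ is not $\kappa$-exceptional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rankzero}]
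Write $\pi\colon J\to A$ for the quotient map. By reducing modulo two primes of good reduction, of different residue characteristics, we can compute an integer $N\geq1$ that kills $A(K)$. Consider the closed subscheme
\[ \mathcal{F}=(\pi\circ\iota)^{-1}(A[N])\subseteq X^d. \]
Its zero-dimensional components can be computed by elimination theory.

Let $P$ be a point of degree $d$. Then $(P_1,\dots,P_d)\in\mathcal{F}$. Suppose that this point lies on a component of positive dimension, and let $B$ be the normalisation of an irreducible curve in $\mathcal{F}$ through it. The map $\pi\circ\iota$ is constant on $B$. So $\omega^{(d)}$ vanishes on $B$ for every $\omega$ in the $a$-dimensional space $\pi^*H^0(A,\Omega^1)$. By Proposition \ref{intersect}, $P$ is not $\kappa$-exceptional.

Every $\kappa$-exceptional point of degree $d$ is therefore a coordinate of a zero-dimensional component of $\mathcal{F}$.
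\end{proof}

\section{Points of Degree $d$ on $X_{ns}(p)$}

In this section $p\geq 11$, $X=X_{ns}(p)$ and $\ell=\ell_p$. The curve $X$ is defined over $\Q$ and has no real points. Its non-cuspidal points classify elliptic curves $E$ together with an embedding $\mathbb{F}_{p^2}\hookrightarrow\mathrm{End}(E[p])$. Over $\C$ they form a quotient $Y=\Gamma\backslash\HH$, where $\Gamma$ is a congruence subgroup of index $p(p-1)$ in $\mathrm{PSL}_2(\Z)$. In particular $2g\leq p^2$. By Abramovich's theorem \cite{Abramovich}, every non-constant function on $X_\C$ has degree at least
\begin{equation}\label{gonality}
\gamma=\tfrac{7}{800}\,p(p-1).
\end{equation}

\subsection{The Jacobian}

By Chen's isogeny \cite{Chen, dSE}, $J$ is isogenous over $\Q$ to the new part of $J_0(p^2)$. This in turn is isogenous to the product of the abelian varieties $A_f$, where $f$ runs over the Galois orbits of weight $2$ newforms on $\Gamma_0(p^2)$.

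\begin{lemma}\label{winding}
Let $\varepsilon>0$. For $p$ sufficiently large, $J$ has an effectively computable quotient $A$ over $\Q$ with $A(\Q)$ finite and $\dim A\geq p^{2-\varepsilon}$.
\end{lemma}

\begin{proof}
Take the quotient corresponding to the newforms with $L(f,1)\neq0$. This condition is Galois invariant, and it can be tested with modular symbols. The group $A(\Q)$ is finite by the theorem of Kolyvagin and Logachev \cite{KL}, and $\dim A$ is the number of such newforms.

Give a newform $f$ the weight $1/(4\pi\|f\|^2)$, where $\|f\|$ is its Petersson norm. Balkanova and Frolenkov \cite{BF} extend the non-vanishing theorem of Iwaniec and Sarnak to prime power level. Their result shows that the total weight of the newforms of level $p^2$ with $L(f,1)\neq0$ is bounded below by a positive constant as $p\to\infty$. By the Hoffstein--Lockhart bound \cite{HL}, each weight is $O_\varepsilon(p^{-2+\varepsilon/2})$. The lemma follows.
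\end{proof}

Let $T_\ell$ be the Hecke correspondence on $X$. It sends a non-cuspidal point to the sum of its $\ell+1$ quotients by subgroups of order $\ell$, with the level structure transported by the isogeny. Put $S=T_\ell\circ T_\ell$.

\begin{lemma}\label{central}
The correspondence $S$ induces a central element of $\mathrm{End}(J_\C)$.
\end{lemma}

\begin{proof}
The Cartan subgroup contains the scalars, so the Eichler--Shimura relation says that $T_\ell$ reduces modulo $\ell$ to the sum of Frobenius and Verschiebung \cite{DLM}. The same is true on $J_0(p^2)$, so Chen's isogeny commutes with $T_\ell$. The $p$-adic Tate module of $J$, tensored with $\overline\Q_p$, is therefore the direct sum of the two-dimensional representations $\rho_f$ attached to the newforms, and $S$ acts on $\rho_f$ as $a_\ell(f)^2$.

An endomorphism of $J_\C$ is defined over a number field, so it commutes with an open normal subgroup $G$ of $\mathrm{Gal}(\overline\Q/\Q)$. It is enough to show that $a_\ell(f)^2=a_\ell(f')^2$ whenever $\mathrm{Hom}_G(\rho_f,\rho_{f'})\neq0$.

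Suppose first that one of the two forms does not have complex multiplication. Its representation is then irreducible on $G$ \cite{RibetCM}, so $\mathrm{Hom}_G(\rho_f,\rho_{f'})$ is a line spanned by an isomorphism. It follows that $\rho_{f'}\cong\rho_f\otimes\chi$ for a character $\chi$. Comparing determinants gives $\chi^2=1$. Both representations are unramified at $\ell$, so $\chi$ is too, and $a_\ell(f')=\pm a_\ell(f)$.

Now suppose that both forms have complex multiplication. The discriminant of the CM field divides the level, so $p\equiv3\pmod4$ and the field is $\Q(\sqrt{-p})$. The prime $\ell$ is inert in this field by its definition. Hence $a_\ell(f)=a_\ell(f')=0$.
\end{proof}

\subsection{Correspondences of Low Degree}

Automorphisms of modular curves are usually studied by combining a commutation relation with a bound for the gonality; see \cite{KM, DLM, DLM2}. We apply this idea to correspondences.

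\begin{proposition}\label{hecke}
Let $Z\subset X\times X$ be an irreducible curve over $\C$ whose projections are both finite of degree at most $\kappa$. Suppose that $2\kappa(\ell+1)^2<\gamma$. If $(P,Q)\in Z$ and $P$ is not a cusp, then $Q$ is not a cusp, and the corresponding elliptic curves are isogenous.
\end{proposition}

\begin{proof}
We view correspondences as maps on divisors. By Lemma \ref{central}, for any $x,y\in X(\C)$ we have a linear equivalence
\[ ZS(x)+SZ(y)\sim SZ(x)+ZS(y). \]
Both sides are effective of degree at most $2\kappa(\ell+1)^2$, so by \eqref{gonality} they are equal. The divisor $ZS(x)-SZ(x)$ is therefore independent of $x$. A given point occurs in $ZS(x)$ or $SZ(x)$ for only finitely many $x$, and so
\begin{equation}\label{commute}
ZS=SZ.
\end{equation}

We will use twice the fact that a finite subset of $X(\C)$ which is stable under $S$ consists of cusps. To see this, note that the iterates under $S$ of a point with $j$-invariant $j(\tau)$ include points with $j$-invariant $j(\ell^{2n}\tau)$ for every $n\geq1$, and these numbers tend to infinity.

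The set of cusps is stable under $S$. By \eqref{commute}, so is its image under $Z$. Hence $Z$ sends cusps to cusps. The same holds for the transpose of $Z$, which satisfies the same hypotheses. So $Z$ restricts to a finite correspondence on $Y$.

Let $\widetilde Z$ be the preimage of $Z$ in $\HH\times\HH$. Call a point of an analytic curve in $\HH\times\HH$ \emph{bad} if some branch of the curve at that point is not the graph of a local biholomorphism. Let $\mathcal{R}\subset Y$ be the image of the set of second coordinates of the bad points of $\widetilde Z$. This set is finite, since a bad point must involve either an elliptic point or a ramification point of $p_1$ or $p_2$.

The branches of $S$ on $\HH$ are M\"obius transformations. So the set defined in the same way for $ZS$ is $\mathcal{R}$, and the set for $SZ$ is $S(\mathcal{R})$. By \eqref{commute}, $\mathcal{R}$ is stable under $S$. It contains no cusps, so it is empty.

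Both projections from the normalisation of $\widetilde Z$ to $\HH$ are therefore local biholomorphisms. They have the path lifting property, because $Z$ is a finite correspondence on $Y$ and $\HH\to Y$ is a branched covering. So they are covering maps. As $\HH$ is simply connected, each irreducible component of $\widetilde Z$ is the graph of some $\alpha\in\mathrm{PSL}_2(\mathbb{R})$. Since $Z$ has finite degree, $\alpha$ commensurates $\Gamma$. The commensurator of $\mathrm{PSL}_2(\Z)$ is $\mathrm{PGL}_2^+(\Q)$, so $\tau$ and $\alpha\tau$ define isogenous elliptic curves for every $\tau\in\HH$.
\end{proof}

\subsection{Applying the Method}

\begin{proof}[Proof of Theorem \ref{cartan}]
Let $A$ be the quotient given by Lemma \ref{winding}, and let $a$ be its dimension. There are no points of degree $1$, so let $2\leq d\leq p^{1-\varepsilon}/\ell$. Then $(d-1)^2\leq a/2$, and Theorem \ref{rankzero} applies with
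\[ \kappa\leq\frac{2gd^2}{a}\leq p^{\varepsilon}d^2. \]
Let $\Sigma_p$ be the union over $d$ of the finite sets it provides. For $p$ sufficiently large we have
\[ 2\kappa(\ell+1)^2\leq 8p^{\varepsilon}d^2\ell^2\leq8p^{2-\varepsilon}<\gamma, \]
so Proposition \ref{hecke} applies to every component of $\cZ_\kappa$.

Let $P\notin\Sigma_p$ be a non-cuspidal point of degree $d$. Then $P$ is not $\kappa$-exceptional. Take the field $F$ given by Lemma \ref{curves}. Each $F$-conjugate of $P$ is joined to $P$ by a chain in which consecutive pairs lie on $\cZ_\kappa$. By Proposition \ref{hecke}, all the elliptic curves in this chain are isogenous.
\end{proof}

\section{Concluding Remarks}

We first explain why the hypotheses are quadratic in $d$. Let $X$ be a smooth plane curve of degree $d\geq4$. The ordered line sections form a surface in $X^d$ on which $\iota$ vanishes, so none of them is isolated in the Chabauty set. For any $\kappa$, the lines through a pair of distinct points on $\cZ_\kappa$ lie on a curve in the dual plane. By Hilbert's irreducibility theorem, infinitely many of the remaining $K$-rational lines cut out points of degree $d$. These points are $\kappa$-exceptional and are not isolated. Taking $B$ to be a general curve in this surface, and $U$ to be the space of all regular differentials, also shows that the threshold $(d-1)^2$ in Proposition \ref{intersect} cannot be replaced by any number smaller than $(d-1)(d-2)/2$.

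Theorem \ref{main} says which points the method isolates, but it does not bound their number. A bound of Coleman's type would require control of the Chabauty set modulo $v$, where new components may appear.

Finally, the second alternative in Theorem \ref{cartan} cannot be removed by this method. The modular involution $w$ acts as $-1$ on $A$, because the newforms occurring in the Jacobian of $X_{ns}^+(p)$ have root number $-1$. So the whole curve of divisors $P+w(P)$ maps to one point of $A$. Finding its rational points needs other ideas, such as quadratic Chabauty; see \cite{HLLMP} for recent progress at individual primes.

\end{document}
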